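\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ind}{\mathrel{\raise0.2ex\hbox{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise-0.9ex\hbox{$\smile$}}}}}
\DeclareMathOperator{\bdd}{bdd}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Lstp}{Lstp}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\SU}{SU}
\newcommand{\CM}{\mathcal M}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title[The group configuration without 4-amalgamation]
{The hyperdefinable homogeneous space from the group configuration, without 4-amalgamation}
\author{Claude}
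\date{Autonomous unpublished manuscript}

\begin{abstract}
In an arbitrary simple theory, the group configuration yields a hyperdefinable homogeneous space. If $\SU$-rank is finite, continuous and definable, a configuration of imaginaries yields a definable one.
\end{abstract}

\maketitle

Hrushovski's group configuration theorem \cite{Hr} (see \cite[Chapter 5]{P}) recognizes a group from forking alone. In a stable theory, six elements with the dependences of a complete quadrilateral come, after an independent extension of the base, from a type-definable group acting transitively on a type-definable set.

For simple theories there have been two partial extensions. Building on Ben-Yaacov's theory of germs \cite{B}, Ben-Yaacov, Toma\v si\'c and Wagner \cite{BTW} constructed a group in every simple theory, and Toma\v si\'c and Wagner \cite{TW} recovered its action. Their group is only \emph{almost} hyperdefinable: it is a quotient by an invariant equivalence relation which need not be type-definable. De Piro, Kim and Millar \cite{DKM} obtained a hyperdefinable group, and Kim \cite{K} a hyperdefinable homogeneous space, assuming a form of 4-amalgamation called model-4-CA. Higher amalgamation holds in many algebraic examples (see \cite{S} for recent work), but there are simple theories in which 4-amalgamation fails over every set \cite{Ko}.

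In this paper we remove the amalgamation hypothesis. \emph{In every simple theory, every bounded quadrangle is equivalent, over an independent model, to the quadrangle of a connected hyperdefinable group acting faithfully and transitively on a hyperdefinable set} (Theorem \ref{main}). When $\SU$-rank is finite, continuous and definable, for instance when the theory has $\SU$-rank 1, a quadrangle of imaginaries comes from a definable group action (Theorem \ref{definable}). As an application, every non-trivial 1-based simple theory has an unbounded hyperdefinable group, and interprets an infinite group if it has $\SU$-rank 1.

The new ingredient is in Section 1. We do not amalgamate over the sides of a triangle, but over those of a longer cycle, where the independence theorem and one invariant type suffice. Consequently the analogue of the equivalence of $R$ and $R'$ in \cite[2.6]{DKM}, proved there for words of length two under model-4-CA, holds outright for words of length four and six. Several other steps follow known patterns. Enlarging the configuration by naming independent points goes back to Hrushovski and to the blow-up in \cite{BTW}. The two-step transitive closure comes from \cite{HKP}, the operation on classes of pairs from \cite{DKM}, and Section 5 uses the stabilizer methods of \cite{W}.

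Throughout, $T$ is a complete simple theory, $\CM$ is a monster model, and letters denote possibly infinitary hyperimaginaries. We treat $\bdd(A)$ as a single hyperimaginary, and call $A$ \emph{boundedly closed} if $\bdd(A)\subseteq\dcl(A)$. Models are boundedly closed. A model \emph{contains} $e$ if $e$ is definable over it. Besides the forking calculus we use the following facts \cite{HKP,W}.
\begin{itemize}
\item (Independence theorem.) Let $A$ be boundedly closed, $B\ind_AB'$, $c\ind_AB$, $c'\ind_AB'$ and $c\equiv_Ac'$. Then there is $d\ind_ABB'$ with $d\equiv_{AB}c$ and $d\equiv_{AB'}c'$.
\item If $B\ind_AB'$, then $\bdd(AB)\cap\bdd(AB')=\bdd(A)$.
\item For a complete type $p$ over $A$, the condition ``$x\models p$ and $x\ind_Ay$'' is type-definable.
\item $\Cb(c/A)$ is definable over any Morley sequence in $\Lstp(c/A)$.
\end{itemize}

\section{Amalgamation along paths}

In this section a model $M$ is named, so that $\emptyset$ is boundedly closed.

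\begin{definition}
An \emph{edge type} is a complete type $q=\tp(a,b)$ such that $a$ and $b$ are boundedly closed and $\tp(b/a)$ extends to a global $M$-invariant type $\fp$. (For hyperimaginary $b$ we mean that $\fp$ is induced by an invariant type of a real tuple over which $b$ is definable.)

Fix such $q$ and $\fp$. Realizations of $\tp(a)$ and $\tp(b)$ are \emph{left} and \emph{right vertices}, regarded as lying in different sorts. A left and a right vertex are \emph{adjacent} if they realize $q$. A \emph{walk} of length $n$ is a sequence $\bar v=(v_0,\dots,v_n)$ in which consecutive terms are adjacent, and its \emph{ends} are $v_0,v_n$. A \emph{path} is a walk which is an independent sequence.
\end{definition}

A realization of $\fp|A$ is independent from $A$ and adjacent to every left vertex in $A$. So two independent left vertices are the ends of a path of each positive even length.

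A \emph{move} replaces an interior vertex $v_i$ of a path by some $v_i'\equiv_{\bdd(v_{i-1}v_{i+1})}v_i$, in such a way that the result is again a path. The reverse of a move is a move.

\begin{lemma}\label{connect}
Let $n\ge4$ be even. Any two paths $\bar v,\bar v'$ of length $n$ with the same left vertices as ends are connected by finitely many moves.
\end{lemma}

\begin{proof}
Call a path $(a,b,a')$, with $b$ a right vertex, \emph{special} if $b\models\fp|\bdd(aa')$. By invariance of $\fp$ this depends only on $\tp(aba')$. Special paths exist and $q$ is complete, so every adjacent pair extends to a special path.

Let $i$ be even with $0<i<n$. Choose $c,c'$ such that $(v_{i-2},v_{i-1},c)$ and $(c',v_{i+1},v_{i+2})$ are special. Since $c\equiv_{v_{i-1}}v_i$, the independence theorem over $v_{i-1}$ gives $w\ind v_{i-2}v_{i-1}v_{i+1}$ with
\[w\equiv_{v_{i-2}v_{i-1}}c,\qquad w\equiv_{\bdd(v_{i-1}v_{i+1})}v_i.\]
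Since $w\equiv_{v_{i+1}}c'$, the independence theorem over $v_{i+1}$ gives $w'\ind v_{i-2}v_{i-1}v_{i+1}v_{i+2}$ with
\[w'\equiv_{\bdd(v_{i-2}v_{i-1}v_{i+1})}w,\qquad w'\equiv_{v_{i+1}v_{i+2}}c'.\]
By extension we can take $w'$ independent from all vertices considered so far. Replacing $v_i$ by $w'$ is then a move which makes both $(v_{i-2},v_{i-1},v_i)$ and $(v_i,v_{i+1},v_{i+2})$ special.

Do this for $i=2,4,\dots,n-2$ in both paths. We may thus assume that all segments $(v_{j-1},v_j,v_{j+1})$ and $(v'_{j-1},v'_j,v'_{j+1})$ with $j$ odd are special, and that the common ends and the interior left vertices of the two paths together form an independent set.

For even $i$, the vertices $v_i,v_i'$ have the same type over a model, so they are linked by finitely many indiscernible sequences. Let $A$ be a model containing these sequences and both paths, and let $\bar d=(d_1,d_3,\dots,d_{n-1})$ be a Morley sequence of $\fp$ over $A$. By invariance the sequences remain indiscernible over $\bar d$. Hence $v_i\equiv_{\bdd(\bar d)}v_i'$ for even $i$.

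Now replace each odd-indexed $v_j$ by $d_j$, then each interior even-indexed $v_i$ by $v_i'$, and finally each $d_j$ by $v_j'$, one vertex at a time. All intermediate sequences are independent. The first and last groups of replacements are moves because the segments are special, and the middle ones are moves by the previous paragraph.
\end{proof}

\begin{definition}
A \emph{companion} of a path $\bar v$ is a sequence $\bar u=(u_0,\dots,u_n)$ of hyperimaginaries such that $u_i\ind\bar v$ and $u_j\in\bdd(u_iv_iv_j)$ for all $i,j$.
\end{definition}

\begin{lemma}\label{routes}
Let $\bar v$ be a path and suppose $u_i\ind\bar v$ for all $i$. Write $i\to j$ for $u_j\in\bdd(u_iv_iv_j)$. If $i\to l\to j$ for two different indices $l\notin\{i,j\}$, then $i\to j$. In particular $\bar u$ is a companion as soon as $i\to j$ holds for $|i-j|\le2$.
\end{lemma}

\begin{proof}
If $l,l'$ are the two indices, then $u_j\in\bdd(u_iv_iv_jv_l)\cap\bdd(u_iv_iv_jv_{l'})$, and $v_l,v_{l'}$ are independent over $u_iv_iv_j$. The last assertion follows by induction on $|i-j|$.
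\end{proof}

The next theorem is our substitute for 4-amalgamation. The edges of a path, together with the pair of its ends, form a cycle, and the theorem amalgamates types given over the sides of this cycle.

\begin{theorem}\label{cycle}
Let $n\ge4$ be even, and let $\bar v,\bar v'$ be paths of length $n$ with the same left vertices as ends. For each companion $\bar u$ of $\bar v$ there is a companion $\bar u'$ of $\bar v'$ such that
\begin{enumerate}
\item $u'_{j-1}u'_jv'_{j-1}v'_j\equiv u_{j-1}u_jv_{j-1}v_j$ for $1\le j\le n$;
\item $u_0'u_n'\equiv_{\bdd(v_0v_n)}u_0u_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \ref{connect} we may assume that $\bar v'$ comes from $\bar v$ by one move, at $i$ say. Put
\[K=\bdd(v_{i-1}v_{i+1}),\qquad Z=\bdd(v_j:j\ne i),\qquad U=u_{i-1}u_{i+1}.\]
As $U\in\bdd(u_{i-1}K)$ and $u_{i-1}\ind\bar v$, we have $U\ind_K\bar v$. Let $\sigma$ be an automorphism over $K$ sending $v_i$ to $v_i'$. Since $Z\ind_Kv_i'$, the independence theorem gives $U'=u'_{i-1}u'_{i+1}$ with
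\[U'\equiv_ZU,\qquad U'\equiv_{Kv_i'}\sigma(U),\qquad U'\ind_K\bar v'.\]
Complete $U'$ to $\bar u'$ so that $(u_j')_{j\ne i}\equiv_Z(u_j)_{j\ne i}$ and $U'u_i'\equiv_{Kv_i'}\sigma(Uu_i)$. Then (1) and (2) hold.

It remains to see that $\bar u'$ is a companion. For $j\ne i$ we have $u_j'\ind Z$ and $u_j'\in\bdd(U'Z)$, so $u_j'\ind\bar v'$. Likewise $u_i'\ind Kv_i'$ and $u_i'\in\bdd(U'Kv_i')$, so $u_i'\ind\bar v'$. For $\bar u',\bar v'$ the relation $j\to k$ holds when $j,k\ne i$, and when $j,k\in\{i-1,i,i+1\}$. The remaining cases follow from \ref{routes}, with $l=i-1$ and $l=i+1$.
\end{proof}

\section{The group configuration}

\begin{definition}
A \emph{group configuration} over $e$ is a tuple $C=(f_1,f_2,f_3,x_1,x_2,x_3)$ with the following properties. In each of the triples $\{f_1,f_2,f_3\}$ and $\{f_l,x_i,x_j\}$, where $\{i,j,l\}=\{1,2,3\}$, every element is bounded over $e$ and the other two. All pairs, and all other triples, are independent over $e$. It is a \emph{bounded quadrangle} if moreover $f_l$ and $\Cb(x_ix_j/ef_l)$ are interbounded over $e$.
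\end{definition}

Replacing each $f_l$ by $\Cb(x_ix_j/ef_l)$ turns any group configuration into a bounded quadrangle. A bounded quadrangle remains one after an independent extension of the base, and after replacing its elements by interbounded ones \cite[2.2]{DKM}. From now on $C$ is a bounded quadrangle over $e$.

Given a function $\lambda$ on the realizations of an edge type, the \emph{labels} of a walk are the values of $\lambda$ on its successive edges.

\begin{proposition}\label{prepare}
There are a model $M$ containing $e$ with $M\ind_eC$, an edge type $q=\tp(ab/M)$, and an $M$-hyperdefinable function $\lambda$ on $q$, such that the following hold over $M$.
\begin{enumerate}
\item $a,b,\lambda(a,b)$ are interbounded with $f_1,f_2,f_3$ respectively.
\item If $(v_0,v_1,v_2)$ is a path, $(u_0,u_1,u_2)$ is a walk starting on the same side and having the same labels, and $u_0\ind\bar v$, then $u_2\in\bdd(u_0v_0v_2)$.
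\end{enumerate}
\end{proposition}

\begin{proof}
All base parameters are displayed in this proof.

\smallskip\noindent\emph{Step 1: naming points.}
Let $\bar f=f_1f_2f_3$. Take Morley sequences $I^1,I^2,I^3$ in $\Lstp(x_1x_2x_3/e\bar f)$ with $\{C,I^1,I^2,I^3\}$ independent over $e\bar f$. Let $X^k_i$ be the sequence of $i$-th coordinates of $I^k$. For $\{i,j,l\}=\{1,2,3\}$ we have $x_i\ind_e\bar f$, hence $x_ix_j\ind_{ef_l}\bar f$. Therefore
\begin{itemize}
\item[(a)] $X^k_i\ind_e\bar f$;
\item[(b)] $\Cb(x_ix_j/ef_l)\in\dcl(X^k_iX^k_j)$;
\item[(c)] each of $f_l,X^k_i,X^k_j$ is bounded over $e$ and the other two.
\end{itemize}
Put $B=eX^1_1X^2_2X^3_3$. By (a) and the choice of the $I^k$, we have $B\ind_eC$.

\smallskip\noindent\emph{Step 2: the model.}
Choose a real representative $\beta$ of $f_2$ with $\beta\ind_Bf_1$, and a Morley sequence $J=(\beta_n)_{n<\omega}$ in $\tp(\beta/Bf_1)$. Then $J\ind_Bf_1$. Take a model $M$ containing $BJ$ with $M\ind_Bf_1$, and a model $N$ containing $Mf_1$. Let $\beta'$ realize the limit of $\tp(\beta_n/N)$ along a non-principal ultrafilter. Then $\beta'$ continues the indiscernible sequence $J$ over $Bf_1$, so $\beta'\ind_{Bf_1}J$. Also $\beta'\ind_JN$ by finite satisfiability. It follows that $M\ind_Bf_1\beta'$. Moving $MN\beta'$ over $Bf_1$, and then $MN$ over $Bf_1\beta$, we may assume that $\beta'=\beta$ and $M\ind_BC$. Thus $M\ind_eC$.

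Since $\tp(\beta/N)$ is finitely satisfiable in the model $M$, so is $\tp(N'/N)$ for some model $N'\supseteq M\beta$. Put $a=\bdd(Mf_1)\in\dcl(N)$ and $b=\bdd(Mf_2)\in\dcl(N')$. A global extension of $\tp(N'/N)$ finitely satisfiable in $M$ shows that $q=\tp(ab/M)$ is an edge type.

\smallskip\noindent\emph{Step 3: the labels.}
Put
\[a^\circ=(f_1,X^2_3),\qquad b^\circ=(f_2,X^1_3),\qquad y=(f_3,X^1_2,X^2_1).\]
By (c) these are interbounded over $M$ with $f_1,f_2,f_3$ respectively. In particular $a^\circ\in\dcl(a)$ and $b^\circ\in\dcl(b)$, and we write $v^\circ$ for the corresponding part of any vertex $v$. For $a'b'\models q$ let
\[Y(a',b')=\{y':a'y'b'\equiv_Mayb\}.\]
By (c), $X^3_2\in\dcl(a)$ and $X^3_1\in\dcl(b)$. So by (b), $\Cb(x_1x_2/ef_3)\in\dcl(ab)$. As $y$ is bounded over $M$ and this canonical base, $Y(a,b)$ is a small set contained in $\bdd(Mf_3)$.

Enumerate $Y(a,b)$ as $\bar y$. Then $Y(a',b')\subseteq Y(a'',b'')$ if and only if there is $\bar y'$ with $a'\bar y'b'\equiv_Ma\bar yb$ all of whose terms lie in $Y(a'',b'')$. So $Y(a',b')=Y(a'',b'')$ is an equivalence relation type-definable over $M$. Let $\lambda(a',b')$ be the class of $a'b'$. An automorphism over $M$ fixes $\lambda(a,b)$ exactly when it fixes $Y(a,b)$ setwise. This gives (1).

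\smallskip\noindent\emph{Step 4.}
Let $\tau=\tp(a^\circ yb^\circ/M)$. We prove the following, which gives (2) on taking $s_i=u_i^\circ$.
\begin{itemize}
\item[($\dagger$)] Let $(v_0,v_1,v_2)$ be a path, and let $y_1,y_2$ lie in the sets $Y$ of its two edges. Suppose that $s_0y_1s_1$ and $s_2y_2s_1$ realize $\tau$ (read backwards if $v_0$ is a right vertex), and that $s_0\ind_M\bar v$. Then $s_2\in\bdd(Ms_0v_0^\circ v_2^\circ)$.
\end{itemize}
We treat the case where $v_0$ is a left vertex. For the other case, interchange the indices $1$ and $2$ in $f_i$ and $X^k_i$.

Write $F(\cdot)$ for first coordinates. Let $S$ be the second coordinate of $v_1^\circ$, corresponding to $X^1_3$, and let $D=\{F(v_0^\circ),F(v_2^\circ),F(s_0)\}$. In the triple $(f_1,f_3,f_2)$ each entry is bounded over $e$ and the other two. Applying this in turn to $v_0^\circ y_1v_1^\circ$, $v_2^\circ y_2v_1^\circ$, $s_0y_1s_1$ and $s_2y_2s_1$, we get $F(s_2)\in\bdd(eDF(v_1^\circ))$. By (c), the same argument with the triple $(f_1,X^1_2,X^1_3)$ gives $F(s_2)\in\bdd(eDS)$.

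The set $D\cup\{F(v_1^\circ)\}$ is independent over $M$, and each of its elements is independent from $M$ over $e$. Hence $D\ind_eF(v_1^\circ)M$, and so $D\ind_eF(v_1^\circ)S$. By (a), $F(v_1^\circ)\ind_eS$. Thus $F(v_1^\circ)\ind_{eD}S$, and $F(s_2)\in\bdd(eD)$. As $s_2\in\bdd(MF(s_2))$, this proves ($\dagger$).
\end{proof}

\section{Type-definability of the equivalence of pairs}

Fix $M,q,\lambda$ as in \ref{prepare}, and name $M$. The elements $a,b,\lambda(a,b)$ are pairwise independent, and each is bounded over the other two. So if one of them lies in $\bdd(A)$, a second is independent from $A$ exactly when the third is. We refer to this as \emph{exchange}. By induction, if $\bar v$ is a walk with labels $\lambda_1,\dots,\lambda_n$, then for each $i$ we have $\bdd(\bar v)=\bdd(v_i\bar\lambda)$, and $\bar v$ is a path if and only if $\{v_i,\lambda_1,\dots,\lambda_n\}$ is independent.

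Two paths starting on the same side are \emph{parallel} if they have the same labels and are independent over them. Every path has a parallel, by extension. If $\bar v$ is a path and $\bar u$ is a walk starting on the same side with the same labels, then $\bar u$ is a parallel path if and only if $u_i\ind\bar v$ for some, equivalently every, $i$. By \ref{prepare} and \ref{routes}, parallel paths are companions of each other.

Let $\Gamma$ be the set of independent pairs $\xi=\xi_0\xi_1$ of left vertices. For even $n\ge2$ define
\begin{quote}
$R_n(\xi,\eta)$ iff there are parallel paths of length $n$ with ends $\xi$ and $\eta$ respectively.
\end{quote}
This is a symmetric type-definable relation on $\Gamma$, and every $\xi$ is related to some $\eta$. If $R_n(\xi,\eta)$, then $\eta_0$ and $\eta_1$ are each independent from $\xi$, and are interbounded over $\xi$. Hence, for any $A$,
\[\eta\ind_\xi A\iff\eta_0\ind\xi A\iff\eta_1\ind\xi A.\]

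\begin{lemma}\label{concat}
\begin{enumerate}
\item If $R_k(aa',cc')$, $R_m(a'a'',c'c'')$ and $\{a,a',a'',c'\}$ is independent, then $R_{k+m}(aa'',cc'')$.
\item $R_2\subseteq R_4\subseteq R_6$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Note that $c,c''\in\bdd(aa'a''c')$. Choose witnesses for the first relation independent from $a''$ over $aa'cc'$, and witnesses for the second independent from everything so far over $a'a''c'c''$. The concatenated walk from $a$ to $a''$ is then a path independent from $c'$. So the concatenated walk from $c$ to $c''$ is parallel to it.

(2) Let $(v_0,v_1,v_2)$ and $(u_0,u_1,u_2)$ be parallel, and put $V_i=v_iu_i$. By \ref{prepare}(2), $v_1\ind V_0V_2$. Let $V_1'=v_1'u_1'$ be a conjugate of $V_1$ over $V_0V_2$, independent from $V_1$ over $V_0V_2$. Then $\{u_0,v_0,v_1,v_1',v_2\}$ is independent. So $(v_1,v_0,v_1')$ and $(u_1,u_0,u_1')$ are parallel, and $v_0\ind V_1V_1'$ by \ref{prepare}(2) again. Let $V_0'=v_0'u_0'$ be a conjugate of $V_0$ over $V_1V_1'$, independent from $V_0V_2$ over $V_1V_1'$. Then $(v_0,v_1,v_0',v_1',v_2)$ is a path independent from $u_0$, with the same labels as $(u_0,u_1,u_0',u_1',u_2)$. Thus $R_2\subseteq R_4$. Cutting paths of length 4 in half and using (1) gives $R_4\subseteq R_6$.
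\end{proof}

Theorem \ref{cycle} enters the construction through the following lemma.

\begin{lemma}\label{trans}
Let $n\ge4$ be even. If $R_n(\xi,\eta)$, $R_n(\xi,\zeta)$ and $\eta\ind_\xi\zeta$, then $R_n(\eta,\zeta)$.
\end{lemma}

\begin{proof}
Let $\bar v$ be a path of length $n$ with ends $\xi$ having a parallel with ends $\eta$. Some other such path has a parallel with ends $\zeta$. By \ref{cycle}, $\bar v$ itself has a parallel whose ends are conjugate to $\zeta$ over $\bdd(\xi)$; note that \ref{cycle}(1) preserves adjacency and equality of labels. So some $\bar v'\equiv_{\bdd(\xi)}\bar v$ has a parallel with ends $\zeta$.

We have $\bar v\ind_\xi\eta$ and $\bar v'\ind_\xi\zeta$. The independence theorem over $\bdd(\xi)$ gives a path $\bar w\ind_\xi\eta\zeta$ having a parallel $\bar u$ with ends $\eta$ and a parallel $\bar u'$ with ends $\zeta$. Now $\zeta_0\ind\eta\bar w$ and $\bar u\in\bdd(\eta\bar w)$. So $\bar u$ and $\bar u'$ are parallel.
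\end{proof}

Put $R=R_6$, and let $E(\xi,\xi')$ be the type-definable relation $\exists\eta\,(R(\xi,\eta)\wedge R(\xi',\eta))$.

\begin{theorem}\label{equiv}
$E$ is an equivalence relation on $\Gamma$ containing $R$. Writing $[\xi]=\xi/E$, we have:
\begin{enumerate}
\item $\xi_0$ and $\xi_1$ are each independent from $[\xi]$, and are interbounded over $[\xi]$;
\item if $[\xi]=[\eta]$ and $\eta_i\ind\xi$ for some $i$, then $R(\xi,\eta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first show:
\begin{itemize}
\item[($*$)] if $E(\xi,\xi')$, $R(\xi,\zeta)$ and $\zeta_0\ind\xi\xi'$, then $R(\xi',\zeta)$.
\end{itemize}
Let $\eta$ witness $E(\xi,\xi')$, chosen with $\eta\ind_{\xi\xi'}\zeta$. Then $\zeta_0\ind\xi\xi'\eta$. By \ref{trans} we get first $R(\eta,\zeta)$, and then $R(\xi',\zeta)$.

Clearly $E$ is reflexive and symmetric. If $E(\xi,\xi')$ and $E(\xi,\xi'')$, take $\zeta$ with $R(\xi,\zeta)$ and $\zeta_0\ind\xi\xi'\xi''$. By ($*$) it witnesses $E(\xi',\xi'')$. If $R(\xi,\xi')$, take $\zeta$ with $R(\xi,\zeta)$ and $\zeta_0\ind\xi\xi'$. By \ref{trans} it witnesses $E(\xi,\xi')$.

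(1) Take $\xi'\equiv_{[\xi]}\xi$ with $\xi'\ind_{[\xi]}\xi$, and $\zeta$ with $R(\xi',\zeta)$ and $\zeta_0\ind\xi\xi'$. Then $\zeta\ind_{[\xi]}\xi$, and $R(\xi,\zeta)$ by ($*$). As $[\xi]=[\zeta]$ and $\xi_i\ind\zeta$, we have $\xi_i\ind[\xi]$. As $\xi_0,\xi_1$ are interbounded over $\zeta$, they are interbounded over $[\xi]$.

(2) Take $\zeta$ with $R(\xi,\zeta)$ and $\zeta_0\ind\xi\eta$. By ($*$), $R(\eta,\zeta)$. Also $\eta_i\ind\xi\zeta$, so $\eta\ind_\zeta\xi$. Apply \ref{trans}.
\end{proof}

Multiplication concatenates paths, so we need to know that longer paths give nothing new.

\begin{lemma}\label{stable}
$R_n\subseteq R$ for every even $n$.
\end{lemma}

\begin{proof}
It suffices to treat $n=8$. Indeed, if $R_n\subseteq R_6$, then cutting off the last two edges and using \ref{concat}(1) gives $R_{n+2}\subseteq R_8$.

Let $\bar v,\bar u$ be parallel of length 8. Since $v_4,u_4$ and the eight labels are independent, $v_0v_4\ind u_4u_8$. Choose paths $(v_0,d,v_4)$ and $(u_4,d',u_8)$ with $\{d,d',\bar v\bar u\}$ independent. Their pairs of labels $\mu,\mu'$ satisfy $\mu\ind\mu'$, $v_4\ind\mu$ and $u_4\ind\mu'$. By the independence theorem and extension, there is $w_4\ind\bar v\bar udd'$ with $w_4\equiv_\mu v_4$ and $w_4\equiv_{\mu'}u_4$. So there are $w_0,w_8$ with
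\[R_2(v_0v_4,w_0w_4),\qquad R_2(u_4u_8,w_4w_8).\]
We also have $R_4(v_0v_4,u_0u_4)$ and $R_4(u_4u_8,v_4v_8)$. By \ref{concat}(2), and \ref{trans} for $n=4$,
\[R_4(u_0u_4,w_0w_4),\qquad R_4(v_4v_8,w_4w_8).\]
Now \ref{concat}(1) gives $R_6(v_0v_8,w_0w_8)$ and $R_6(u_0u_8,w_0w_8)$. Hence $[v_0v_8]=[u_0u_8]$, and $R(v_0v_8,u_0u_8)$ by \ref{equiv}(2).
\end{proof}

\section{The generic group operation on $\Gamma/E$}

We use Wagner's hyperdefinable group chunk theorem.

\begin{fact}[{\cite[4.7.1]{W}}]\label{chunk}
Let $\pi$ be a hyperdefinable set and $*$ a hyperdefinable function from independent pairs in $\pi$ to $\pi$, both over $\emptyset$. Suppose that
\begin{enumerate}
\item for independent $\alpha,\beta$, the product $\alpha*\beta$ is independent from $\alpha$ and from $\beta$;
\item for independent $\alpha,\beta,\gamma$, we have $(\alpha*\beta)*\gamma=\alpha*(\beta*\gamma)$;
\item for independent $\alpha,\beta$ there are $\gamma,\gamma'$, each independent from $\alpha$ and from $\beta$, with $\alpha*\gamma=\beta=\gamma'*\alpha$.
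\end{enumerate}
Then there are a hyperdefinable group $G$ and a hyperdefinable bijection from $\pi$ onto the set of generic elements of $G$ which carries $*$ to the group multiplication.
\end{fact}

Let $\pi=\Gamma/E$. For independent left vertices $a,a',a''$ put
\[[aa']*[a'a'']=[aa''].\]
This describes a type-definable ternary relation on $\pi$. By \ref{equiv}(1), exchange applies to the triples $(a,a',[aa'])$. So left vertices $a_0,\dots,a_m$, with consecutive ones independent, form an independent set if and only if $\{a_i,[a_0a_1],\dots,[a_{m-1}a_m]\}$ is independent. Here $i$ is arbitrary, and any of the pairs may be reversed.

\medskip\noindent{\bf Claim 1.} \emph{For independent $\alpha_1,\dots,\alpha_m\in\pi$ there are independent $a_0,\dots,a_m$ with $\alpha_i=[a_{i-1}a_i]$. The same holds with any of the pairs reversed.}

Suppose $a_0,\dots,a_{m-1}$ have been found, and let $\alpha_m=[cc']$. Then $a_{m-1}\ind\alpha_1\dots\alpha_{m-1}$, $c\ind\alpha_m$ and $a_{m-1}\equiv c$. By the independence theorem we may assume $a_{m-1}=c\ind\alpha_1\dots\alpha_m$. Put $a_m=c'$. For a reversed pair, interchange $c$ and $c'$.

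\medskip\noindent{\bf Claim 2.} \emph{$*$ is a function on independent pairs.}

Existence is Claim 1. Let $(a,a',a'')$ and $(c,c',c'')$ be independent triples representing the same pair $(\alpha,\beta)$. Take a third, $(d,d',d'')$, independent from both over $\alpha\beta$. As $d'\ind\alpha\beta$, we have $d'\ind aa'a''$. By \ref{equiv}(2), $R(aa',dd')$ and $R(a'a'',d'd'')$. So $R_{12}(aa'',dd'')$ by \ref{concat}(1), and $[aa'']=[dd'']$ by \ref{stable}. In the same way $[cc'']=[dd'']$.

\medskip\noindent{\bf Claim 3.} \emph{$*$ satisfies the hypotheses of \ref{chunk}.}

For independent $a,a',a''$, the classes $[aa'],[a'a''],[aa'']$ are pairwise independent. This gives (1). For (2), apply Claim 1 with $m=3$; both sides equal $[a_0a_3]$. For (3), write $\alpha=[aa']$, $\beta=[aa'']$ by Claim 1, and take $\gamma=[a'a'']$. The element $\gamma'$ is found symmetrically.

\medskip
We identify $\pi$ with the set of generic elements of the resulting group $G$.

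\begin{theorem}\label{group}
There are a model $M$ containing $e$ with $M\ind_eC$, a group $G$ hyperdefinable over $M$, and $g_1,g_2,g_3\in G$, each generic over $M$, such that $g_2=g_3g_1$ and $\bdd(Mg_i)=\bdd(Mf_i)$ for each $i$.
\end{theorem}

\begin{proof}
Let $a,b$ be as in \ref{prepare}, and $\mu=\lambda(a,b)$. Choose $a^*\equiv_ba$ with $a^*\ind_bC$, and put $\mu^*=\lambda(a^*,b)$. Choose a left vertex $o\ind Ca^*$. By exchange, $o\mu^*\ind C$ and $\{o,\mu^*,a,a^*\}$ is independent. Put
\[g_1=[ao],\qquad g_2=[a^*o],\qquad g_3=[a^*a].\]
Then $g_2=g_3g_1$, and each $g_i$ is independent from $o\mu^*$. Over $o\mu^*$, the element $g_1$ is interbounded with $a$, and $g_2$ with $a^*$, hence with $b$.

Let $\eta$ be the ends of a path parallel to $(a^*,b,a)$. Then $g_3=[\eta]$ and $\eta\ind_{\mu\mu^*}a^*a$, so $g_3\in\bdd(\mu\mu^*)$. Conversely $\mu\in\bdd(a^*\mu^*g_3)$ and $a^*\ind\mu\mu^*g_3$, so $\mu\in\bdd(\mu^*g_3)$. It remains to enlarge $M$ to a model containing $o\mu^*$ and independent from $C$.
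\end{proof}

\section{The homogeneous space}

We use freely the theory of generic elements of hyperdefinable groups \cite[\S4.3]{W}. Over a named base, if $g$ is generic and independent from $A$, and $h\in G\cap\bdd(A)$, then $gh$ and $hg$ are generic and independent from $A$. A point $s$ of a homogeneous space is \emph{generic} if $gs\ind g$ whenever $g\ind s$. The image in $G/H$ of a generic element of $G$ is generic. We write $G^0_M$ for the smallest $M$-hyperdefinable subgroup of bounded index.

\begin{fact}[{\cite[4.4.8 and \S4.5]{W}}]\label{stab}
Let $G$ be hyperdefinable over a model $M$, and work over $M$.
\begin{enumerate}
\item If $S\subseteq G$ is hyperdefinable and non-empty, and $h^{-1}h'\in S$ for all independent $h,h'\in S$, then $S\cdot S$ is a hyperdefinable subgroup, and $S$ contains all its generic elements.
\item If $p$ is a generic type of $G$ and $h$ is generic in $G^0_M$, then there is $\gamma\models p$ with $\gamma\ind h$ and $\gamma h\models p$.
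\end{enumerate}
\end{fact}

\begin{lemma}\label{coset}
Work over a model. Let $g,k$ be independent generic elements of a hyperdefinable group $G$. Let $x\in\bdd(k)$ and $x'\in\bdd(gk)$ be interbounded over $g$. Then there is a hyperdefinable subgroup $H$ such that $kH$ is interbounded with $x$, and $gkH$ with $x'$. If $k\in\bdd(x)$, we can take $H=1$.
\end{lemma}

\begin{proof}
We may assume $x,x'$ boundedly closed. Put $l=gk$. It suffices to find $H$ with
\[x'\in\bdd(lH)\quad\text{and}\quad kH\in\bdd(x).\]
Indeed, as $g\ind l$ and $g\ind k$, we then get
\[lH\in\bdd(gx')\cap\bdd(l)=\bdd(x'),\qquad x\in\bdd(g,kH)\cap\bdd(k)=\bdd(kH).\]
This also proves the last assertion of the lemma.

Let $S$ be the hyperdefinable set of $h\in G$ which have a \emph{witness}, that is, a pair $(m,z)$ with $(m,z)\equiv(mh,z)\equiv(l,x')$ and $m\ind h$. By the independence theorem, independent $h,h'\in S$ have a common witness $(m,z)\ind hh'$. Then $(mh,z)$ is a witness for $h^{-1}h'$. So $H=S\cdot S$ is a subgroup, and it contains $S$ because $1\in S$.

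Let $h$ be generic in $H$. Then $h\in S$, and after conjugating $h$ we may assume that $(l,x')$ is a witness. So $x'\in\bdd(l)\cap\bdd(lh)$. Choose $m\in lH$ independent from $(l,h)$ over the hyperimaginary $lH$. Then $h\ind(l,m)$, so $m^{-1}lh\ind(l,m)$ by genericity in $H$. Hence $lh\ind_ml$, and by transitivity $lh\ind_{lH}l$. Thus $x'\in\bdd(lH)$.

Now take $k'\equiv_xk$ with $k'\ind_xk$. As $(g,x')\ind_xk$, the independence theorem gives $(g_0,z)\ind_x(k,k')$ with
\[(g_0,z,k)\equiv_x(g_0,z,k')\equiv_x(g,x',k).\]
Then $g_0\ind(k,k')$, and $(g_0k,z)$ is a witness for $k^{-1}k'$. So $kH=k'H\in\bdd(k)\cap\bdd(k')=\bdd(x)$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $T$ be any simple theory, and $C=(f_1,f_2,f_3,x_1,x_2,x_3)$ a bounded quadrangle over $e$. Then there are a model $M$ containing $e$ with $M\ind_eC$, and a group $G=G^0_M$ acting faithfully and transitively on a set $X$, all hyperdefinable over $M$, with the following property. There are generic $g_1,g_2\in G$ and $s_3\in X$, independent over $M$, such that for
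\[g_3=g_2g_1^{-1},\qquad s_2=g_1s_3,\qquad s_1=g_2s_3\]
we have $\bdd(Mf_i)=\bdd(Mg_i)$ and $\bdd(Mx_i)=\bdd(Ms_i)$ for $i=1,2,3$. If $f_2\in\bdd(ex_1x_3)$, the action can be taken regular.
\end{theorem}

\begin{proof}
Start with $M,G,g_i$ from \ref{group}, replace $f_i$ by $g_i$, and work over $M$.

\smallskip\noindent\emph{Step 1: the action.}
Let $(g_2',g_3',o)$ be a conjugate of $(g_2,g_3,x_1)$ over $g_1x_2x_3$, independent from $C$ over $g_1x_2x_3$. Put $k=(g_2')^{-1}$, so that $g_1k=(g_3')^{-1}$. Then $o\ind C$, the set $\{o,k,g_1,g_2\}$ is independent, $x_3\in\bdd(o,k)$ and $x_2\in\bdd(o,g_1k)$. Enlarge $M$ to contain $o$, independently from $Ck$ over $o$.

By \ref{coset} there is $H$ such that, in $X=G/H$, the point $s_3=kH$ is interbounded with $x_3$, and $s_2=g_1s_3$ with $x_2$. Let $s_1=g_2s_3=g_3s_2$. As $\{g_2,g_3,x_1\}$ is independent,
\[s_1\in\bdd(g_2,x_1)\cap\bdd(g_3,x_1)=\bdd(x_1).\]
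So $\{g_2,g_3,s_1\}$ is independent too, and $x_1\in\bdd(g_2,s_1)\cap\bdd(g_3,s_1)=\bdd(s_1)$.

If $f_2\in\bdd(ex_1x_3)$, then $k\in\bdd(x_3)$ and we take $H=1$. The next two steps preserve regularity.

\smallskip\noindent\emph{Step 2: connectedness.}
Let $P=G\times G$, and let $p$ be the generic type $\tp(g_1,g_2/M)$. Take $c=(c_1,c_2)\models p$ and a model $M'$ containing $Mc$. Let $(h_j)_j$ be an $M'$-independent family of elements of $P^0_M$, generic over $M'$, which meets every coset of $P^0_{M'}$ in $P^0_M$. By \ref{stab}(2), the independence theorem and compactness, there is $\gamma\models p$ independent from $M'(h_j)_j$ with $\gamma h_j\models p$ for all $j$. As $c^{-1}\gamma\in P^0_M$, we have $c^{-1}\gamma h_j\in P^0_{M'}$ for some $j$. Moreover $\gamma h_j\ind M'$.

Moving $M'$ over $M$, we may therefore assume that $M'\ind C$ and $c_i^{-1}g_i\in G^0_{M'}$ for $i=1,2$. Replace $M$ by $M'$, $G$ by $G^0_{M'}$, $g_i$ by $c_i^{-1}g_i$ for $i=1,2$, and $X$ by the $G^0_{M'}$-orbit of $s_3$. There are boundedly many such orbits, so this one is hyperdefinable over $M'$. The six elements change only by translations defined over $M'$.

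\smallskip\noindent\emph{Step 3: faithfulness.}
Let $(t_n,g_1t_n)_{n<\omega}$ be a Morley sequence in $\Lstp(s_3s_2/g_1)$. Then $\bar t\ind g_1$, and $g_1\in\bdd(\bar t,g_1\bar t)$ because the quadrangle is bounded. Let $L$ be the pointwise stabilizer of $\bar t$. If $h\in L$ and $h\ind_{\bar t}g_1$, then $g_1h\ind(\bar t,h)$. But $g_1\in\bdd(\bar t,g_1h)$, so $h\in\bdd(\bar t,g_1h)$, and hence $h\in\bdd(\bar t)$. Every type in $L$ over $\bar t$ has such a realization, so $L$ is bounded.

The kernel $K$ of the action is thus the intersection of $L$ with boundedly many point stabilizers. So $K$ is bounded and hyperdefinable. Being $M$-invariant, it is hyperdefinable over $M$. Replace $G$ by $G/K$; each $g_i$ is interbounded with $g_iK$.
\end{proof}

\section{Definable groups and 1-based theories}

Consider the following condition on $\CM^{eq}$. It holds, for example, when $T$ has $\SU$-rank 1.
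\begin{itemize}
\item[(D)] Every definable set has finite $\SU$-rank, every type of an imaginary contains a formula of the same rank, and for each formula $\chi(s,t)$ and each $r$ the set $\{t:\SU(\chi(\CM,t))=r\}$ is definable.
\end{itemize}
We use Wagner's theorem that a type-definable group in a supersimple theory is an intersection of definable groups \cite[5.5.4]{W}. By the chain condition it has bounded index in one of them.

\begin{theorem}\label{definable}
Assume {\rm(D)}, and let $C$ be a bounded quadrangle of imaginaries. Then the conclusion of \ref{main}, apart from $G=G^0_M$, holds with $G$, $X$ and the action definable in $\CM^{eq}$.
\end{theorem}

\begin{proof}
We may assume that $e$ is a model. The proof of \ref{prepare} uses only (a) and (c) for $I^1$ and $I^2$, so we may cut these two sequences to a finite length. Then $a^\circ,b^\circ,y$ are imaginaries, and the sets $Y$ are finite. Name $M$, and let $G$ and $\pi$ be as in Section 4. Vertices, labels and elements of $\pi$ all have the same rank $r$.

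Choose a formula $\psi\in\tau$ which implies that each of its three arguments is algebraic over the other two and lies in a fixed $M$-definable set of rank $r$. The hypotheses of ($\dagger$), and the negation of its conclusion, are type-definable. So by compactness we may also assume that ($\dagger$) holds with $\psi$ in place of $\tau$.

Let $\bar v$ be a path of length 6 with left ends; we say it \emph{represents} $[v_0v_6]$. A \emph{$\psi$-walk} along $\bar v$ is a sequence $(s_0,\dots,s_6)$ whose consecutive terms satisfy $\psi$, in the appropriate order, with some element of the set $Y$ of the corresponding edge. Let $W(\bar v)$ be the set of ends of $\psi$-walks. It is uniformly definable from the labels of $\bar v$. It has rank $r$, since $s_6$ is algebraic over $s_0$ and the labels, and a parallel path supplies a point of rank $r$.

If $\SU(s_0/\bar v)=r$, then each $s_i$ has rank $r$ over $\bar v$, so $s_i\ind\bar v$. By ($\dagger$) and \ref{routes}, $\bar s$ is then a companion of $\bar v$. Moreover $\bar s$ is interalgebraic with $s_0$ together with the labels, so it has rank $7r$, and $\SU(s_0s_6)=2r$.

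\smallskip\noindent{\bf Claim.} \emph{Let $\bar v,\bar v'$ represent $\alpha$, and let $st\in W(\bar v)$ have rank $r$ over $\bar v$. Then $\bdd(st)=\bdd(s\alpha)$, and some conjugate of $st$ over $\bdd(\alpha)$ lies in $W(\bar v')$ and has rank $r$ over $\bar v'$.}

Passing through a third path, we may assume that the ends $\xi,\xi'$ of $\bar v,\bar v'$ are also the ends of parallel paths $\bar w,\bar w'$ of length 6. By \ref{cycle} and extension, after conjugating over $\bdd(\xi)$ we may assume that $st$ lies in $W(\bar w)=W(\bar w')$ and has rank $r$ over $\bar w\bar w'$. As $\xi\ind_\alpha\xi'$, we get $t\in\bdd(s\xi)\cap\bdd(s\xi')=\bdd(s\alpha)$. Since $\SU(st)=2r=\SU(s\alpha)$, also $\alpha\in\bdd(st)$. Finally apply \ref{cycle} to $\bar w'$ and $\bar v'$. This proves the claim.

\smallskip
Call paths $\bar v,\bar w$ representing $\alpha,\beta$ a \emph{free pair} if $\{\alpha\beta,v_0,\dots,v_5,w_0,\dots,w_5\}$ is independent. Free pairs exist for all $\alpha,\beta\in\pi$, and freeness is type-definable. Put
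\[\rho(\alpha,\beta)\iff\SU(W(\bar v)\cap W(\bar w))=r\ \text{ for a free pair $\bar v,\bar w$ representing $\alpha,\beta$}.\]
The choice of the free pair does not matter. Indeed, let $st\in W(\bar v)\cap W(\bar w)$ have rank $r$ over $\bar v\bar w$, and let $\bar v',\bar w$ be another free pair. Then $st\ind_\alpha\bar w$ and $\bar v'\ind_\alpha\bar w$. The claim and the independence theorem over $\bdd(\alpha)$ give a point of rank $r$ in $W(\bar v')\cap W(\bar w)$. The same applies to the second path, and any two free pairs are linked by three such changes.

By (D), both $\rho$ and its complement in $\pi\times\pi$ are therefore type-definable. The same amalgamation shows $\rho(\alpha,\alpha)$. If $\rho(\alpha,\beta)$, then for $st$ as above $\alpha\in\bdd(st)=\bdd(s\beta)$ and $s\ind\alpha\beta$, so $\alpha\in\bdd(\beta)$.

Let $N$ be the set of $n\in G$ such that
\[\rho(gh,\gamma)\leftrightarrow\rho(gnh,\gamma)\quad\text{for all $g,h,\gamma\in G$ with }gh,\ gnh,\ \gamma\in\pi.\]
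Then $G\setminus N$ is type-definable, and $N$ is closed under conjugation. Fix a generic type $p$. As $\rho$ is reflexive, $N$ lies in the type-definable set
\[Z=\{n\in G:\exists g\models p\ (g\ind n\wedge\rho(g,gn))\}.\]
For such $n,g$ we have $g\in\bdd(gn)$, so $n\in\bdd(gn)$, while $n\ind gn$. Hence $Z\subseteq\bdd(\emptyset)$. So for $n\in N$, the elements $gn^{\pm1}h=(gng^{-1})^{\pm1}gh$ are generic exactly when $gh$ is. It follows that $N$ is a bounded normal subgroup. It is type-definable, since
\[N=Z\cap\bigcap_{n\in Z\setminus N}(G\setminus nN).\]

Thus equality modulo $N$ and its negation are both type-definable on representatives. By compactness $G/N$ is a type-definable group in $\CM^{eq}$. Let $G^*$ be a definable group in which it has bounded index. Then \ref{group} holds for $G^*$ and the elements $g_iN$. Carry out Step 1 of \ref{main} in $G^*$, and replace $H$ by a definable subgroup in which it has bounded index; corresponding cosets are interbounded. Any new parameters can be added to $M$ independently from $C$. Step 3 then divides by a finite kernel.
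\end{proof}

We do not know whether (D) can be weakened to supersimplicity.

Recall that $T$ is \emph{non-trivial} if, over some set, there are three pairwise independent hyperimaginaries which are not independent. The group in the following corollary was obtained under model-4-CA in \cite[5.1]{DKM}, and we build the quadrangle in the same way.

\begin{corollary}
Let $T$ be simple, 1-based and non-trivial. Then there is an unbounded hyperdefinable bounded-by-Abelian group over a model. If $T$ has $\SU$-rank 1, then $T$ interprets an infinite group.
\end{corollary}

\begin{proof}
Work over a set over which $a_0,b_0,c_0$ witness non-triviality. Put $a=\bdd(a_0)\cap\bdd(b_0c_0)$, and define $b,c$ symmetrically. By 1-basedness $a\notin\bdd(\emptyset)$. From $b_0\ind_ba_0c_0$ we get $a\in\bdd(bc_0)$, and then from $c_0\ind_ca_0b_0$ we get $a\in\bdd(bc)$. By symmetry, each of the pairwise independent elements $a,b,c$ is bounded over the other two.

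Take $a'b'\equiv_cab$ with $a'b'\ind_cab$, and let $z=\bdd(aa')\cap\bdd(bb')$. Any three of $a,b,a',b'$ are independent and bound the fourth. Since $aa'\ind_zbb'$, the elements $a,a'$ are interbounded over $z$, and so are $b,b'$. Also $z$ is independent from each of the four. By exchange $(a,b,c,b',a',z)$ is a group configuration. It is a bounded quadrangle, because each $f_l$ is bounded over $x_ix_j$.

Theorem \ref{main} gives an unbounded group $G=G^0_M$. In a 1-based theory the commutator subgroup of $G^0_M$ is bounded and central \cite[4.8.4]{W}. This proves the first assertion.

If $T$ has $\SU$-rank 1, it eliminates hyperimaginaries \cite{BPW}. So we can take $a_0,b_0,c_0$ to be imaginaries, and then all six elements are interbounded with imaginaries over the base. Apply \ref{definable}.
\end{proof}

\end{document}
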